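\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cyc}{\mathsf C}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Cycles of the Planar Lorentz Mirror Model at Low Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

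\begin{document}

\begin{abstract}
The Lorentz mirror model is a random spatial permutation of the directed edges of $\Z^2$. We prove that for every sufficiently small mirror density $p>0$ all of its cycles are almost surely finite. The cycle through a given edge is longer than $t$ with probability asymptotic to $c(p)/\log t$, where $c(p)\sim 8\pi/p$. The proof is an induction on scales. When contacts between pieces of trajectory are evenly spread, a sparse resampling turns trajectories into random walks, and this spreads the contacts at a larger scale. We compute the leading correction to the random walk approximation and find that it makes the approximation better at the next scale, so that the induction never has to stop.
\end{abstract}

\maketitle

\section{Introduction}

Random permutations that move each point of a lattice a short distance occur in the study of Bose gases, quantum magnets and transport in disordered media. One wants to know whether they have long cycles, and how the cycle lengths are distributed. These questions are well understood on the complete graph~\cite{Sch}. In finite dimensions they are much harder, since a cycle must respect everything that it has already seen. Elboim and Sly~\cite{ES} found the infinite cycles conjectured by T\'oth~\cite{To} for the interchange process in dimensions $d\ge5$, where a path seldom meets its distant past. Hammond and Helmuth~\cite{HH} obtained the Poisson--Dirichlet law for a directed model on two-dimensional tori, where paths meet constantly. They show that two mesoscopic pieces of cycle have a predictable number of contacts, so that resampling at contacts acts as a mean-field dynamics. Their pieces are supplied by an asymmetry of the torus, and they ask for the method to be carried to other models. We iterate it through infinitely many scales, each supplying the pieces for the next, and so treat a model in the full plane.

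This is the mirror model of Ruijgrok and Cohen~\cite{RC}. A long-standing conjecture says that all its trajectories are finite at every mirror density $p>0$; see \cite[\S13.3]{Gr} and~\cite{EGH}. For $p=1$ this follows from critical percolation~\cite{Gr}. We know of no published proof for any $p<1$. Kozma and Sidoravicius~\cite{KS} showed that a trajectory reaches distance $r$ with probability at least $1/(2r+1)$, which rules out a proof by exponential decay. There are localization results on cylinders~\cite{Li,Ry}. At low density, Elboim, Gloria and Hern\'andez~\cite{EGH} proved diffusion up to time $\exp(\log^2p)$ in dimensions $d\ge4$.

Simulations~\cite{ZKC,OP} and field theory~\cite{MNR,JRS,NSSO} predict that the planar model lies in a `Goldstone phase', in which trajectories are nearly Brownian and close up only logarithmically slowly. We prove the conjecture and this logarithmic law for all small $p$.

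\subsection{The Mirror Model: Definition and Results}

Independently at each site of $\Z^2$, place a two-sided diagonal mirror with probability $p$, the two orientations being equally likely. Call this law $\mu_p$. Light travels along edges, turns at mirrors and goes straight at other sites. This defines a permutation of the directed edges. Its cycles, with orientation ignored, are the \emph{trajectories}. Let $\cyc$ be the trajectory through a fixed edge, and $|\cyc|$ its number of edges.

\begin{theorem}\label{thm:main}
There is $p_0>0$ such that, for every $0<p\le p_0$, almost surely all trajectories are finite. Moreover, there is $c(p)\in(0,\infty)$ such that
\[
\P[|\cyc|\ge t]\sim\frac{c(p)}{\log t},\qquad
\P[\diam\cyc\ge r]\sim\frac{c(p)}{2\log r},\qquad t,r\to\infty .
\]
As $p\to0$, uniformly in $t,r\ge1$,
\[
\P[|\cyc|\ge t]=\frac{1+o(1)}{1+\frac p{8\pi}\log t},\qquad
\P[\diam\cyc\ge r]=\frac{1+o(1)}{1+\frac p{4\pi}\log r}.
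\]
\end{theorem}

\subsection{Heuristics and Proof Outline}

\subsubsection{Heuristic for the logarithm}
Let $M(t)$ be the density of edges on trajectories longer than $t$. Suppose that these trajectories are diffusive, with variance $\sigma t/(2M)$ in each coordinate. The \emph{stiffness} $\sigma=\sigma(t)$ is roughly the number of pieces of length $t$ in a box that one such piece typically spans. Initially $\sigma\approx2/p$.

When $\sigma$ is large, a piece mostly meets other pieces, and should behave as a random walk. It then closes at time $t$ with conditional probability $1/(4\pi\sigma t)$. A random walk that returns to its starting site may also retrace its steps, whereas light cannot. This raises the stiffness at the same relative rate. Thus
\begin{equation}\label{eq:flow}
\frac{d\log M}{d\log t}=-\frac1{4\pi\sigma},\qquad
\frac{d\log\sigma}{d\log t}=\frac1{4\pi\sigma},
\end{equation}
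whose solution is the law in Theorem~\ref{thm:main}. These are the one-loop equations of the physics literature~\cite{JRS,NSSO}. The sign in the second equation is essential: it means that the small parameter $1/\sigma$ decreases.

\subsubsection{Proof outline}\

\textbf{Resampling and the associated walk.} In Section~\ref{sec:net} we change the state of a very sparse random set of sites, which nearly preserves $\mu_p$. A new trajectory follows an old one for a while and then turns onto another, imitating a Markov chain. A configuration is \emph{good} if its contacts are spread out and this chain has an approximately Gaussian kernel. Section~\ref{sec:walk} shows that the approximation improves at longer times.

\textbf{Concentration of contacts.} Section~\ref{sec:expl} compares the new trajectories with the chain. Section~\ref{sec:step} deduces that the new configuration is good at a larger scale. This is so even if the old one was arbitrary in one small region, which lets us square the failure probability.

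\textbf{Closure and stiffness.} Section~\ref{sec:loop} proves \eqref{eq:flow} at any good scale. Section~\ref{sec:end} completes the induction.

The use of contacts together with resampling comes from~\cite{HH}. Coupling a trajectory to a Markovian one until a recollision is classical; see \cite{LT,ES,EGH}. Inductions that tolerate isolated bad regions are used in \cite{BK,SZ}. Our variance bound for the corrector follows the idea of Gloria and Otto~\cite{GO}. Apart from standard concentration inequalities~\cite{BLM,Fr}, the proof uses no outside results.

\subsection{Future Directions}
Small density is needed to start the induction. For other values of $p$ one would have to find a first good scale. On a square torus one expects the long cycles to have the Poisson--Dirichlet law with parameter $1/2$, and our contact estimates should be useful for proving this. For the planar interchange process the stiffness is expected to decrease, so that an induction of the present kind could cover only finitely many scales.

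\subsection{Conventions and Notation}
Set $\eps=10^{-5}$. An absolute constant $K_0\ge10$ is fixed in Section~\ref{sec:end}. We put $K=100K_0$ and $A=20K$, and take $p$ small in terms of these. Each scale has a large parameter $n\ge1/(2p)$, and $b=\log n$.

We write $f\lesssim g$ if $|f|\le b^Cg$ for an absolute constant $C$. An event is \emph{negligible} if its probability is $O(n^{-j})$ for every fixed $j$, and its complement then holds \emph{with overwhelming probability} (w.o.p.). Geometric variables take values in $\{1,2,\dots\}$. Truncating them at $b^2$ times their mean has a negligible effect, and we do so without comment. Concentration inequalities are applied to sums with a finite range of dependence by splitting them into independent families. Finally, $k_t$ is the centred Gaussian density with covariance $tI$.

\section{Networks and switching}\label{sec:net}

This section defines the property that will be passed from scale to scale.

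\subsection{Hubs and the walk}
The four half-edges at a site $v$ are its \emph{legs}. The state $\omega_v$ is one of the three ways to split them into two pairs, called \emph{passages}. The \emph{partner} $\bar x$ of a passage $x$ is the other passage at the same site. A \emph{ray} from $v$ leaves along a leg and follows the trajectory. It \emph{returns} when it next arrives at $v$; until then it does not depend on $\omega_v$. Let $V_R(\omega)$ be the set of sites whose four rays all reach distance $R$ before returning, and put
\[
\alpha_4(R)=\P[0\in V_R],\qquad \alpha_2(R)=\P[\diam\cyc\ge R].
\]

A \emph{network} $(\omega,V)$ is a configuration together with a set $V$ of sites, called \emph{hubs}. In a network only passages at hubs are counted, and the \emph{length} of a path is its number of such passages.

A \emph{scale} is a triple $(T,L,\rho)$, to be thought of as a length, the distance covered in that length, and the density of passages. We set $n=\rho L^2/T$, and always have $T\ge n/3$. \emph{Distances are measured in units of $L$}, except in the arguments of $V_R$ and $\alpha_j$. Each passage has \emph{weight} $w=1/(nT)$, and norms and inner products refer to these weights. We work on square tori with side between $n^4$ and $n^{10A}$, and write $\Vol$ for the area. Displacements are computed in the universal cover.

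\begin{definition}
Let $\X$ be the set of passages on trajectories of length at least $T$. For $x\in\X$, put $Jx=\bar x$ if $\bar x\in\X$, and $Jx=x$ otherwise. Let $S$ be the kernel on $\X$ that chooses a direction uniformly and moves along the trajectory by a geometric number of passages with mean $T$, conditioned to be at most $b^2T$. The \emph{walk} has kernel $P=SJ$. We also set
\[
\ell=\lceil b^{100}\rceil,\qquad Q=\tfrac12(P^\ell+P^{\ell+1}),\qquad
G_\lambda=\sum_{j\ge1}\tfrac1\lambda\big(1-\tfrac1\lambda\big)^{j-1}P^j .
\]
\end{definition}

Both $S$ and $J$ are symmetric. Hence $P$ is doubly stochastic, $QJ$ is symmetric, and $P^*=JPJ$. As $J$ preserves positions, estimates for $P$ also hold for $P^*$.

\subsection{Good networks}
A \emph{segment} is a path along a trajectory of length at most $T$. A passage $x$ is \emph{bad} if a ray from a leg of $\bar x$ returns within length $b^4T$. Thus either $\bar x$ lies on a short trajectory, or $\bar x$ is close to $x$ along a common trajectory. A hub is bad if one of its passages is. Put
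\[
\vartheta=e^{b^{1/3}}/n,\qquad \theta=n^{2\eps-1}.
\]

\begin{definition}\label{def:good}
A network is \emph{good} at a scale if the following hold.
\begin{enumerate}
\item[(G1)] Every segment has diameter at most $b^4$.
\item[(G2)] Two segments with no common passage share at most $\vartheta T$ hubs.
\item[(G3)] Every segment has at most $\theta T$ bad passages.
\item[(G4)] In every axis-parallel square with side in $[1,2]$, the weight of $\X$ and the weight of all passages both equal the area up to a factor $1\pm b^{-40}$. For $x,y\in\X$,
\[
|Q(x,y)-wk_\ell(x-y)|\le b^{-40}w/\ell,\qquad
Q\big(x,\{y:|y-x|>b^5\sqrt\ell\}\big)\le n^{-1/2}.
\]
\end{enumerate}
It is \emph{good at a point $z$} if (G1) holds for segments meeting $B(z,b^{200})$, and the other conditions hold for the segments, squares and passages $x$ meeting $B(z,1)$.
\end{definition}

Goodness at $z$ is determined inside $B(z,2b^{200})$, so it has the same probability in the plane as on our tori. Conditions (G2) and (G3) imply
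\begin{equation}\label{eq:sup}
P^2(x,y)\lesssim\theta/T,\qquad P^j(x,y)\lesssim\vartheta/T\quad(j\ge3).
\end{equation}
Indeed, a step of $S$ ends at a bad passage with probability $\lesssim\theta$. It ends at a passage that is not bad, with partner in a given segment, with probability $\lesssim\vartheta$. Finally $\theta^2\le\vartheta$ and $S(x,y)\le C/T$.

\begin{lemma}\label{lem:empty}
For large $T$, the network with no mirrors in which every site is a hub is good at the scale $(T,T,2)$, and has no bad hubs.
\end{lemma}
\begin{proof}
Trajectories are lines, so (G1)--(G3) and the weight condition are immediate. The walk makes independent two-sided geometric steps, alternately horizontal and vertical, of variance $2-1/T$. The rest of (G4) follows from Chernoff's bound and Fourier inversion. Averaging over $\ell$ and $\ell+1$ removes the parity constraint.
\end{proof}

\subsection{Switching}
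To \emph{switch} a site is to replace its state by one of the other two, chosen uniformly. Independent rounds of switching with probabilities $q_j$ amount to one round with probability $q$, where
\begin{equation}\label{eq:compose}
1-\tfrac32q=\prod_j(1-\tfrac32q_j).
\end{equation}
Switching every site of the empty configuration with probability $p$ gives $\mu_p$. Define
\[
\nu(T)=\frac2p+\frac{\log T}{4\pi},\qquad R(T)=\sqrt T\,\nu(T)^{-A}.
\]
The \emph{canonical network at $T$} is $(\omega,V_{R(T)}(\omega))$, with $\omega\sim\mu_p$.

\begin{lemma}\label{lem:switch}
Suppose that $n/\nu(T)\in[\frac12,2]$, that $R(T)\ge1$, and that the torus has at most $n^KT$ sites. Obtain $\omega'$ by switching each hub of the canonical network with probability $q\le2/T$. Then the law of $\omega'$ is within $n^{-2K}$ of $\mu_p$ in total variation. W.o.p., for all $R\le nR(T)$, the sets $V_R(\omega)$ and $V_R(\omega')$ differ in at most $n^{-2K}T$ sites.
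\end{lemma}
\begin{proof}
Let $\eta=n^{-A/2}$. Make each site a candidate with probability $q/\eta$, and switch each candidate hub with probability $\eta$. Two candidates lie within $R(T)$ lattice units of each other with probability at most $n^{K+3-A}$. Otherwise, condition on the candidates and on the states of all other sites. This determines which candidates are hubs, and leaves their states independent. Switching changes the law of each by relative entropy $O(\eta^2/p)$. The expected total is $O(n^{K+1-A/2})$, and Pinsker's inequality gives the first claim. For the second, there are w.o.p.\ at most $n^{K+1}$ switches, and each affects $O(R^2)$ sites.
\end{proof}

\section{The walk on a good network}\label{sec:walk}

We first give deterministic estimates, and then use independence to improve the accuracy of (G4).

\subsection{Regularity}
Fix a good network, and let $\cE(u)=\langle u,(I-P)u\rangle$. The Dirichlet form of $Q$ is at most $(\ell+1)^2\cE$, and $Q(x,y)\ge cw/\ell$ when $|x-y|\le10$. Chaining through neighbouring squares gives
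\begin{equation}\label{eq:poinc}
\|u-\bar u_s\|_2^2\lesssim s^2\cE(u),
\end{equation}
where $\bar u_s$ is obtained by averaging $u$ over the squares of a tiling of side $s\ge1$.

Let $d(x)$ be the mean displacement in one step from $x$. Since $S$ is symmetric, $\sum d=0$. So there is a unique $\chi$ with $(I-P)\chi=d$ and $\sum\chi=0$. Then $H(x)=x+\chi(x)$ is harmonic for the walk.

\begin{lemma}\label{lem:lip}
If $(I-P)u=f$, then $|u(x)-u(y)|\lesssim(1+|x-y|)(\|f\|_2+\|f\|_\infty)$. Moreover,
\begin{equation}\label{eq:chi}
|\chi(x)-\chi(y)|\le b^{-9}(\sqrt\ell+|x-y|).
\end{equation}
\end{lemma}
\begin{proof}
In this proof measure distance in units of $\sqrt\ell$, and rescale $w$ accordingly. Put $r=b^5$ and $\delta=b^{-40}$, and let $[u]=\max_{|x-y|\le1}|u(x)-u(y)|$. Tile the torus by squares as in (G4), and cut each into cells of equal area, one for each of its passages in $\X$. Let $\tilde u$ equal $u(Jx)$ on the cell of $x$.

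Given $|x_0-x_1|\le1$, set $g=\sum_{t\ge1}(k_t(\cdot-x_0)-k_t(\cdot-x_1))$, periodized. Then
\[
g-k_1*g=k_1(\cdot-x_0)-k_1(\cdot-x_1),\qquad
|\nabla^jg(z)|\le C(1+|z-x_0|)^{-1-j}\quad(j=0,1).
\]
Since $Jg=g$ and $QJ$ is symmetric,
\[
\langle g,(I-Q)u\rangle=\frac w2\sum_{x,y}Q(x,Jy)\,(g(x)-g(y))\,(u(Jx)-u(Jy)).
\]
By (G4), this differs from
\[
\frac12\iint k_1(z-z')(g(z)-g(z'))(\tilde u(z)-\tilde u(z'))\,dz\,dz'
=k_1*\tilde u(x_0)-k_1*\tilde u(x_1)
\]
by at most $C\delta r^4[u]\int\sup_{B(z,2r)}|\nabla g|\,dz\le C\delta r^6[u]$. Also $|Qu(x)-k_1*\tilde u(x)|\le C\delta r^3[u]$, and $\|g\|_2\lesssim1$. Hence
\[
[u]\le b^C\big(\|(I-Q)u\|_2+\|(I-Q)u\|_\infty\big)+Cb^{-10}[u].
\]
The first claim follows, as $(I-Q)u$ is a sum of $O(\ell)$ terms $P^jf$. Now apply the same comparison to $H$. Here $(I-Q)H=0$, and the linear part of $H$ contributes zero to the double integral. We obtain $[\chi]\le Cb^{-10}(1+[\chi])$, which gives \eqref{eq:chi}.
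\end{proof}

Since $(\lambda-1)(I-P)G_\lambda=P-G_\lambda$, the lemma gives, for $\lambda\ge2$,
\begin{equation}\label{eq:Glip}
|G_\lambda f(x)-G_\lambda f(y)|\lesssim\lambda^{-1}(1+|x-y|)(\|Pf\|_2+\|Pf\|_\infty).
\end{equation}
By (G4) and \eqref{eq:chi}, the increment of $H$ in a step of $Q$ has covariance $\ell(I+O(b^{-9}))$.

\begin{lemma}\label{lem:green}
The walk on a good network has the following properties.
\begin{enumerate}
\item[(i)] W.o.p.\ its first $t\le n$ steps have diameter at most $Cb\sqrt t+b^C$.
\item[(ii)] Let $b^{200}\le r\lesssim1$. From outside $B(z,10r)$, it leaves $B(z,n)$ before entering $B(z,r)$ with probability at least $c/b$. From any point, its expected number of visits to $B(z,r)$ before leaving $B(z,n)$ is $\lesssim1$.
\item[(iii)] We have $\sum_{j=\ell}^nP^j(x,y)\lesssim w$. Suppose that each step earns a reward in $[0,a]$, with mean $f(x)$ when it starts from $x$. Then the total reward in $n$ steps is $\lesssim a+\|f\|_1$, in mean and w.o.p.
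\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is Freedman's inequality for $H$. For (ii), add a constant to $H$ so that it vanishes at a passage next to $z$. By Taylor's formula and the covariance estimate, $|H|^{1/b}$ is a submartingale for the $Q$-chain outside $B(z,2r)$. Optional stopping gives the first claim. The exit time of $B(z,10r)$ has mean $\lesssim1$, since $|H|^2$ has positive drift. This gives the second claim.

By (i), a return from distance $n$ within $n$ steps is negligible. So (ii) and the bound $P^\ell\le2Q\lesssim w$ give the first claim of (iii), and hence the bound in mean. If $a'\ge a$ bounds this mean from every starting point, the Markov property shows that the total exceeds $3ja'$ with probability at most $2^{-j}$. Take $j=b^2$.
\end{proof}

\subsection{Homogenization}
A random network is \emph{admissible} if it satisfies three conditions. It is a function of i.i.d.\ variables at the sites, equivariant under the symmetries of the torus. The state and hub status of a site depend only on the variables within distance one. The event $\cG$ that it is good has probability at least $1-\Vol^{-10}$. For such a network define
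\[
\bar m=\frac{\E[\one_\cG\, w\#\X]}{\Vol},\qquad
\av f=\frac{\E[\one_\cG\sum_{x\in\X}f(x)]}{\E[\one_\cG\,\#\X]},\qquad
\beta=\frac{\E[\one_\cG\, w\#\{\text{bad hubs}\}]}{\Vol}.
\]
Let $2D$ be the $\av\cdot$-average of the mean square increment of $H$ in one step. Then $\bar m$ and $D$ are $1+O(b^{-9})$. A \emph{field of range $r$} is a translation-covariant function $f(x)$ of the network in $B(x,r)$.

\begin{lemma}\label{lem:var}
Let $f$ be a field of range $\lesssim1$ with $|f|\lesssim1$ and $\sum f=0$ on $\cG$. Let $(I-P)u=f$ and $\sum u=0$. Then $\av{u^2}\lesssim\av{f^2}+1/n$.
\end{lemma}
\begin{proof}
First, if $e$ sums to zero and is supported in a ball of radius $\lesssim1$, then
\begin{equation}\label{eq:dipole}
\|(I-P)^{-1}e\|_2\lesssim\|e\|_2.
\end{equation}
To see this, take $g$ with $\sum g=0$ and $\|g\|_2=1$. The function $(I-P^*)^{-1}(I-Q^*)g$ has norm $O(\ell)$. Since $\|Q^*g\|_\infty\lesssim1$, the function $(I-P^*)^{-1}Q^*g$ has oscillation $\lesssim1$ on the ball, by Lemma~\ref{lem:lip}. Pairing their sum with $e$ proves \eqref{eq:dipole}.

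Resample the variables in one square of a tiling of side about one, and use primes for the result. Suppose that both networks are good. They agree, together with their walks and fields, outside a ball $B$ of radius $\lesssim1$. Let $c$ be the average of $u$ on the triple $3B$. Define $\tilde u$ on $\X'$ to be $c$ in $B$ and $u$ elsewhere. Then $e=f'-(I-P')\tilde u$ sums to zero and is supported in $2B$. Moreover $u'-\tilde u$ equals $(I-P')^{-1}e$ minus the mean of $\tilde u$. So the averages $\bar u,\bar u'$ over the tiles satisfy
\[
\|\bar u-\bar u'\|_2^2\lesssim
\|f\|^2_{L^2(3B)}+\|f'\|^2_{L^2(3B)}+\|u-c\|^2_{L^2(3B)}+c^2/\Vol .
\]
Set $u=0$ off $\cG$. Since $|u|\lesssim\Vol$ by Lemma~\ref{lem:lip}, the case that one network is not good contributes less than $1/n$ below.

Sum over the resampled square, and use the Efron--Stein inequality and \eqref{eq:poinc}. As $\sum u=0$, we have $\|u\|_2\le\|u-\E\bar u\|_2$. The result is
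\[
\av{u^2}\lesssim\av{f^2}+\E[\cE(u)]/\Vol+\av{u^2}/\Vol+1/n .
\]
The lemma follows because $\cE(u)=\langle u,f\rangle\le\|u\|_2\|f\|_2$.
\end{proof}

In particular $\av{|\chi|^2}\lesssim1$. Let $d_t(x)$ and $t\,a_t(x)$ be the mean and second moment matrix of the displacement in $t$ steps from $x$. Comparing with the martingale $H$, and using lattice symmetry, we get
\begin{equation}\label{eq:moments}
\av{|d_t|}\lesssim1,\qquad \av{a_t}-DI\lesssim t^{-1/2}.
\end{equation}

\begin{proposition}\label{prop:llt}
Fix $\lambda\in[e^{\sqrt b/2},n^{1-5\eps}]$, and a field $f$ of range $\lesssim\lambda^{1/3}$ with $|f|\lesssim1$ and $\av f=0$. Let $g$ be the density with Fourier transform $\hat g(\xi)=(1+\lambda D|\xi|^2/2)^{-1}$. On $\cG$, outside a negligible event, the following hold for all $x,y\in\X$.
\begin{enumerate}
\item[(i)] $G_\lambda f(x)\lesssim\lambda^{-1/12}$.
\item[(ii)] The displacement $\Delta$ in a step of $G_\lambda$ satisfies $|\E_xe^{i\xi\cdot\Delta}-\hat g(\xi)|\le\lambda^{-1/20}$ for $|\xi|\le\lambda^{-0.49}$. Also $\E_x\Delta\lesssim\lambda^{1/2-1/40}$.
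\item[(iii)] For $3\le j\lesssim1$, we have $\bar m\,G_\lambda^j(x,y)/w-g^{*j}(x-y)\lesssim\lambda^{-1.01}$. This also holds for $j=2$ if $\lambda\ge n^{1/10}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $t=\lceil\lambda^{2/3}\rceil$, and tile the torus by squares of side $s\asymp\lambda^{5/12}$. By Lemma~\ref{lem:green}(i), $a_t\lesssim1$ and $d_t\lesssim\sqrt t$, and up to negligible errors these fields have range $\lesssim\sqrt t$. Replace each field by zero wherever goodness fails within its range, and apply the Hoeffding and Bernstein inequalities. W.o.p.\ on $\cG$, every tile has weight $\bar ms^2(1+O(\lambda^{-1/12}))$, and the tile averages of $f$ and $a_t-DI$ are $\lesssim\lambda^{-1/12}$. Also, the average of $|d_t|$ on any ball of radius $\sqrt\lambda$ is $\lesssim1$.

(i) Let $\psi=QG_\lambda(x,\cdot)/w$. Lemma~\ref{lem:green} shows that $\psi\lesssim1/\lambda$, and that $\psi$ is concentrated within distance $b^C\sqrt\lambda$ of $x$. The resolvent equation gives $\cE(\psi)\le\|\psi\|_\infty/(\lambda-1)$. By \eqref{eq:poinc}, $\|\psi-\bar\psi_s\|_1\lesssim s/\sqrt\lambda$. Thus $\langle\psi,f\rangle\lesssim\lambda^{-1/12}$. The rows of $QG_\lambda$ and $G_\lambda$ differ by $\lesssim1/\lambda$ in total variation, so (i) follows. We used only the bounds on $f$ and on its tile averages.

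(ii) Let $e(x)=e^{i\xi\cdot x}$ and $\phi=t^{-1}\sum_{j<t}P^je$. Then $\phi-e\lesssim|\xi|\sqrt t$, and
\[
(P-I)\phi=t^{-1}(P^t-I)e
=e\,\Big(\frac{i\xi\cdot d_t}t-\frac{\xi\cdot a_t\xi}2+O(b^C|\xi|^3\sqrt t)\Big).
\]
Insert this in $P\phi=G_\lambda\phi-(\lambda-1)G_\lambda(P-I)\phi$. We have $G_\lambda|d_t|\lesssim1$ by Lemma~\ref{lem:green}(iii). The proof of (i) gives $G_\lambda[(a_t-DI)e]\lesssim\lambda^{-1/12}+|\xi|s$. Therefore
\[
e-\hat g(\xi)^{-1}G_\lambda e\lesssim\lambda^{-1/12+0.03},
\]
which is the first claim. For the second, take imaginary parts at $|\xi|=\lambda^{-1/2-1/40}$.

(iii) Now let $\psi=QG_\lambda^j(x,\cdot)/w$. Since $\|QG_\lambda(x,\cdot)/w\|_2\lesssim\lambda^{-1/2}$, \eqref{eq:Glip} gives $\psi(y)-\psi(y')\lesssim(1+|y-y'|)\lambda^{-3/2}$. So, with $s_1=b\lambda^{0.49}$,
\[
\bar m\psi(y)-\langle\psi,k_{s_1^2}(\cdot-y)\rangle\lesssim\lambda^{-1.01}.
\]
By Fourier inversion and $j$ applications of (ii), the inner product is $g^{*j}(x-y)$ up to an error $\lesssim s_1^{-2}\lambda^{-1/20}+s_1^2\lambda^{-2}$. Finally, the coefficients of $P^i$ in $G_\lambda^j$ and $QG_\lambda^j$ differ by $\lesssim\lambda^{-2}$, and vanish for $i<j$. So \eqref{eq:sup} and Lemma~\ref{lem:green}(iii) allow us to remove $Q$.
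\end{proof}

\section{Exploring the switched configuration}\label{sec:expl}

\subsection{Comparison with the walk}
Fix a good network $(\omega,V)$ and $T'\in[e^{\sqrt b/2}T,\infty]$. Obtain $\omega'$ by switching each hub with the probability $q$ given by
\begin{equation}\label{eq:q}
(1-q)(1-1/T')=1-1/T .
\end{equation}
W.o.p.\ every path of $\omega$ of length $b^2T$ contains a switched hub, and every segment contains at most $b^2$ of them.

We reveal $\omega'$ by following rays, one after another, and we stop a ray before it repeats an explored edge. At each passage the ray tosses two coins. The first succeeds with probability $q$. At a hub not yet visited it decides whether the hub is switched, and elsewhere it has no effect. The second succeeds with probability $1/T'$. The ray \emph{rings} if either coin succeeds, which has probability $1/T$. The ring is \emph{extra} if the second coin succeeds.

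At a switched hub the ray \emph{turns} onto a leg of the partner passage. The leg is uniform on the first visit and \emph{forced} on the second. At an extra ring we may, by a rule fixed in advance, ignore it, stop, or \emph{jump} to a uniform leg of the partner passage. Rings and forced turns cut the rays into \emph{pieces}. Each piece is a path of $\omega$, and w.o.p.\ has length at most $b^2T$.

\begin{definition}
The \emph{zone} of a passage consists of the passages within length $3b^4T$ of it along $\omega$. It is \emph{active} if the passage has begun a piece, or belongs to a hub from which a ray has started. A ring at $u$ is a \emph{remote collision} if $\bar u$ lies in an active zone but not within length $b^4T$ of $u$, or if both coins succeed. Otherwise it is a \emph{local collision} if $u$ is bad. A piece is \emph{ordinary} if it begins with a turn or jump at a ring that is not a collision.
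\end{definition}

An ordinary piece starts in $\X$, with no explored passage and no known switch within length $b^4T$. Hence a string of ordinary pieces follows the walk exactly. We call such a string a \emph{stretch}. By (G2) and (G3), given the past, the next ring is
\begin{equation}\label{eq:coll}
\text{a local collision with probability}\lesssim\theta,\qquad
\text{a remote one with probability}\lesssim Z\vartheta,
\end{equation}
where $Z$ is the number of active zones within distance $b^9$.

\begin{lemma}\label{lem:expl}
Suppose that the rays have total length at most $NT$, and that there are at most $k$ starts and ignored extra rings, where $(k+b)N\le n^{1-4\eps}$. W.o.p.\ there are at most $b$ collisions, there are $O(k+b)$ pieces that are not ordinary, and each unit square meets $\lesssim k$ pieces. As long as these bounds hold, the conditional probability of a further collision is $\lesssim kN\theta$.
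\end{lemma}
\begin{proof}
Suppose that there have been $j$ collisions. A maximal string of pieces that are not ordinary begins with a start, an ignored ring or a collision, so there are at most $k+j$ strings. A ring inside a string is ignored or is a collision. It remains to count forced turns.

Call an unexplored path of $\omega$ a \emph{gap} if it has length at most $b^2T$ and both its ends are known switches. A piece between two forced turns uses up a gap. A newly found switch creates at most four gaps. It creates none if it ends an ordinary piece without a collision. Hence $O(k+j)$ gaps are created, and $O(k+j)$ pieces are not ordinary.

Stop at collision number $b+1$. By Lemma~\ref{lem:green}(iii), w.o.p.\ each stretch has $\lesssim1$ pieces meeting any unit square. So $Z\lesssim k$, and each ring is a collision with probability $\lesssim k\theta$. There are $\lesssim N$ rings, and $kN\theta\le n^{-2\eps}$. Thus $b+1$ collisions is a negligible event.
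\end{proof}

\subsection{Rays near a defect}
We must also follow rays through a region about which nothing is known. A ray may explore a positive fraction of all the passages near that region. We show that this heavily explored set cannot spread.

Let $\cN^\circ$ be good. Let $U_j$ be concentric balls of radii $3b^{200}100^j$, and let $U\supset U_5$ be a further concentric ball of radius $\lesssim1$. A network is \emph{defective}, with model $\cN^\circ$, if it agrees with $\cN^\circ$ outside $U_0$ and has no hubs in $U_0$. We switch its hubs in $U$ with some probability $q_U\in[q,1/T]$. In $U$ we adjust the second coin so that rings still have probability $1/T$, and we ignore extra rings.

\begin{lemma}\label{lem:defect}
Let $T'\le e^{2\sqrt b}T$. In a defective network explore $m\le e^{b^{2/5}}$ rays, each making at most $b^{101}T'$ passages outside $U$. W.o.p.\ $\lesssim m$ pieces meet $U_4\setminus U_3$. The implicit exponent does not depend on $U$.
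\end{lemma}
\begin{proof}
The walk in this proof is that of $\cN^\circ$. Say that it \emph{escapes} when it reaches distance $n$ from the centre. Let $1\le\Gamma\lesssim1$ bound its expected number of visits to $U_3$ before escape, and put $\eta=1/(b^3\Gamma)$.

\emph{A safe set.} For $\cS\subset\X$, let $u(x)$ be the probability that the walk from $x$ escapes with all later positions in $\cS$. Start with $\cS=\X\setminus U_1$, and repeatedly delete a point of $\cS\cap U_3$ at which $u<\eta$. Initially $u\ge c/b$ outside $U_2$, by Lemma~\ref{lem:green}(ii). Decomposing at the last visit to a deleted point shows that $u$ decreases in total by at most $\eta\Gamma=b^{-3}$. So the final set $\cS$ contains $\X\setminus U_2$, and $u\ge\eta$ on $\cS$.

Call $y$ an \emph{exit} if $Jy\in\cS$. Cut the trajectories of $\X$ into blocks with lengths in $[T/3,T]$. A block is \emph{useful} if it has at least $\eta^2T$ exits; all blocks outside $U_2$ are useful. Put $s=2\log(1/\eta)$. A step \emph{fails} if it lands outside $\cS$, or if it starts in $U_3$ and either is longer than $sT$ or rings in a block that is not useful. From any point of $\cS$, the walk escapes without failing with probability at least $\eta-C\Gamma\eta^2\ge\eta/2$. In particular, every point of $\cS$ is within length $sT$ of a useful block.

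\emph{Attempts.} A useful block is \emph{reached} once a ray has come within length $sT$ of it along $\omega$. Unless this happens at a start, the ray is then heading towards the block, or has just turned or jumped in a uniform direction. It cannot have made a forced turn, since both passages of a known switch have been touched before. The path to the block is unexplored. So the ray goes on to ring at an exit of the block with probability at least $c\eta^4$.

An \emph{attempt} begins when a block is reached in this way while no attempt is in progress. It fails if the ray does not ring at such an exit, or later makes a step that fails. It is \emph{interrupted} if the ray ends, if an extra ring is ignored, or if there is a ring at a passage that is bad or whose partner lies in the zone of a reached block.

Until failure or interruption, the ray follows the walk. Indeed, a step that does not fail stays within length $sT$ of useful blocks not previously reached, so it meets no known switch. It rings at an exit, whose partner is in $\cS$ and is therefore either unexplored or in the zone of a reached block. Thus each attempt avoids failure with conditional probability at least $c\eta^5$.

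\emph{Counting.} Stop the exploration after $m e^{b^{2/5}}$ attempts. By Lemma~\ref{lem:green}(iii), each attempt w.o.p.\ makes $\lesssim1$ steps in $U$. So $n^{o(1)}$ blocks are reached in all, and (G2) and (G3) show that w.o.p.\ there are at most $b$ interruptions of the last kind. There are $O(mb^{101})$ of the other kinds. Hence w.o.p.\ there are $\lesssim m$ attempts, and $\lesssim m$ blocks are reached in $U_5$.

Each block has at most $b^2$ switched hubs. By (G3), w.o.p.\ no family of more than $b$ trajectories outside $\X$ is connected by switches. A piece meeting $U_4\setminus U_3$ lies on reached blocks, or on such a family attached to a reached block or a start. The bound follows.
\end{proof}

In a defective network we count collisions only on pieces outside $U_4$, and treat each piece meeting $U_4\setminus U_3$ as a start. Lemma~\ref{lem:expl} then applies outside $U_3$, with $k\lesssim m$, and stretches follow the walk of $\cN^\circ$. \emph{We fix the radius of $U$} so that, when $m\le b^3$, a string of pieces that are not ordinary and that begins in $U_5$ stays w.o.p.\ at distance $b^{10}$ from the complement of $U$.

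\section{Concentration of contacts}\label{sec:step}

\subsection{One round of switching}
Let $\cN^\circ$ be admissible at the scale $(T,L,\rho)$, and let $e^{\sqrt b/2}\le\Lambda\le e^{2\sqrt b}$. Define the \emph{new scale}
\[
(T',L',\rho')=(\Lambda T,\ \sqrt{D\Lambda}\,L,\ \bar m\rho),
\qquad\text{so that}\quad n'=\bar mDn=(1+O(b^{-9}))n .
\]
Hubs are switched with the probability in \eqref{eq:q}. Note that $b^C\ll n\vartheta\ll\Lambda^c$ for all constants $C,c>0$, and that $\Lambda=n^{o(1)}$.

\begin{proposition}\label{prop:step}
Suppose that $\beta\le\theta/\Lambda$. Outside a negligible event, if $\cN^\circ$ is good then it has the following property. Let $(\omega,V)$ be either
\begin{enumerate}
\item[(A)] a good network that agrees with $\cN^\circ$ outside a translate of $U$, or
\item[(B)] a defective network with model $\cN^\circ$, whose hubs in $U$ are removed from $V$ after switching.
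\end{enumerate}
Then w.o.p.\ $(\omega',V')$ is good at the new scale, simultaneously for all $V'$ such that
\begin{equation}\label{eq:Vprime}
\#(V'\setminus V)\le n^{-2}T',\quad\text{and each site of $V\setminus V'$ has a ray of $\omega'$ returning within length $T'/4$.}
\end{equation}
Moreover, the switched version of $\cN^\circ$ has $\beta'\lesssim\beta+\Lambda^2\vartheta$.
\end{proposition}

\begin{proof}
We assume the conclusions of Proposition~\ref{prop:llt} for $\cN^\circ$ and $\lambda=\Lambda$, including the estimate on the weights of tiles. By (G3), (G4) and Bernstein's inequality, we may also assume that in each ball of radius $\sqrt\Lambda$ the bad passages of $\X$ have weight $\lesssim\theta$, and the passages outside $\X$ have weight $\lesssim1$.

Apart from an initial part of length at most $b^2T$, each path of $\omega'$ is a ray from a switched hub. The expected number of switched hubs is $n^{O(1)}$, and so is the number of trajectories longer than $T/n$. By a union bound it therefore suffices to consider rays with given starts.

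We prove (G1)--(G3), with room to spare, for paths of $V$-length $2T'$, and with $b^5T'$ in the definition of a bad passage. They then follow for $V'$. Indeed, on a trajectory longer than $T'/4$, every passage at a site of $V\setminus V'$ is bad in this sense, so lengths change by a factor $1+o(1)$.

\medskip\noindent\textbf{Diameters.}
A ray of length $2T'$ has w.o.p.\ $O(b^2)$ collisions and extra rings. So it has $O(b^2)$ stretches; in case (B) this holds for each excursion outside $U_4$. By Lemmas~\ref{lem:green}(i) and~\ref{lem:expl}, its diameter is $O(b^3\sqrt\Lambda)$. This gives (G1).

\medskip\noindent\textbf{Contacts.}
Explore two rays of length $2T'$. Each unit square meets $\lesssim1$ pieces of the first. So by (G2), a path of $\omega$ of length $b^2T$ disjoint from the first ray shares at most $a\lesssim\vartheta T$ hubs with it. This handles the initial parts, and the pieces of the second ray that are not ordinary. Reward a step of the walk with the number of its passages whose partners lie on the first ray, capped at $a$. The mean reward has $L^1$ norm at most $CwTT'$. By Lemma~\ref{lem:green}(iii), the rays share $\lesssim\vartheta T+T'/n$ hubs. This gives (G2).

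\medskip\noindent\textbf{Bad passages.}
Call $x$ \emph{newly bad} if a ray of $\omega'$ from $\bar x$ returns within length $b^5T'$. Let $\phi(x)=1$ if $x$ is bad in $\omega$. Otherwise let $T\phi(x)$ be the number of bad passages within length $b^2T$ of $\bar x$, so that $\phi(x)\lesssim\theta$.

Suppose that $O(b^2)$ rays have been explored, and obey the bounds of Section~\ref{sec:expl}. Suppose also that the hub of $x$ is not switched and that $\bar x$ is in no active zone. We claim that, conditionally,
\begin{equation}\label{eq:newbad}
\P[x\text{ is newly bad}]\lesssim\phi(x)+\Lambda^2\vartheta .
\end{equation}
Assume that $x$ is not bad, and explore the two rays from $\bar x$. By \eqref{eq:coll}, the right side bounds the probability of each of three events: a remote collision, two local collisions, and a local collision no later than the first turn of its ray.

A single later local collision cannot cause a return. If it leads onto a short trajectory, that trajectory is unexplored. If it leads to a nearby passage of the same trajectory, the only known switches within reach are the collision itself and the preceding turn. A forced turn at the latter sends the ray along an unexplored continuation of its earlier path, away from the start of that path. In each case the next turn begins an ordinary piece. In case (B), the other pieces that are not ordinary stay deep inside $U$. Thus, outside the three events, the rays meet neither their starting hub nor the end of an earlier ray. This proves \eqref{eq:newbad}. Averaging it over $x$ gives the bound on $\beta'$.

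Now explore a ray $\gamma$ of length $3T'$. The sum of $\phi$ over a piece is $\lesssim\theta T$, and the $L^1(\X)$ norm of $\phi$ on the relevant ball is $\lesssim\theta$. So $\sum_{x\in\gamma}\phi(x)\lesssim\theta T$ w.o.p., by Lemma~\ref{lem:green}(iii). Choose $\lceil b^2\rceil$ of the $3T'$ positions along $\gamma$ independently and uniformly, and test them in turn; a position beyond the end of $\gamma$ counts as not newly bad. By (G2) and \eqref{eq:newbad}, each is newly bad with conditional probability at most
\[
\pi\lesssim\theta/\Lambda+\Lambda^2\vartheta .
\]
This bounds a moment of the newly bad fraction. By Markov's inequality the fraction is w.o.p.\ at most $e\pi$, which gives (G3).

The same argument, with $x$ uniform in a square of side about $\sqrt\Lambda$, shows that a fraction $\lesssim\theta$ of its passages in $\X$ are newly bad. A passage on a trajectory of $\omega'$ shorter than $2T'$ has a newly bad partner. With the estimate on tiles, this gives the weight condition in (G4).

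\medskip\noindent\textbf{The new kernel.}
Let $j\in\{\ell',\ell'+1\}$. We must estimate $(S'J')^{j-1}S'(x,y)$. Moving $x$ or $y$ by length $b^2T$ changes the weights of $S'$ by a factor $1+O(b^2/\Lambda)$, apart from mass $O(1/T')$. So by \eqref{eq:sup} we may assume that both lie at switched hubs. Explore their trajectories for length $2b^2T'$ in each direction.

Let $\mu$ be the law of the partner of the passage at a two-sided geometric distance from $y$, with mean $T'$. Discard from $\mu$ the hubs that are switched, are bad in $\cN^\circ$, or lie within distance $b^9$ of $U$. They have mass $\lesssim1/\Lambda$. By (G2), a path of $\omega$ of length $b^2T$ then has $\mu$-mass $\lesssim\vartheta/\Lambda$.

A \emph{sample} starts from $x$, follows $\omega'$, and jumps at every extra ring. Let $Y$ be $1/T'$ times the $\mu$-mass that it traverses between extra rings $j-2$ and $j-1$. W.o.p.\ $Y\lesssim n\vartheta w'$, and we truncate it at this level. By (G3) at the new scale, a sample agrees with the walk of $(\omega',V')$ except with probability $\lesssim\theta$. Together with \eqref{eq:sup} at the new scale, this gives
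\begin{equation}\label{eq:Y}
(S'J')^{j-1}S'(x,y)=\E[Y\mid\omega']+O(w'\Lambda^{-1/2}).
\end{equation}

Take $m=\lceil(n\vartheta)^4\rceil$ samples, independent given $\omega'$. By Hoeffding's inequality, their average is w.o.p.\ within $b^Cw'/(n\vartheta)$ of $\E[Y\mid\omega']$. By (G2) and (G3) at the new scale, w.o.p.\ at most $b$ samples repeat an explored edge after their first jump.

Now reveal $\omega'$ along the samples. If a sample is about to repeat an edge, or the bounds of Section~\ref{sec:expl} fail, continue it as the walk of $\cN^\circ$. For that walk, with $i$ extra rings remaining, the expected future contribution to $Y$ is $u_i=G_\Lambda^iJ\mu$. Since $\|S\mu\|_1\le w$ and $\|S\mu\|_\infty\lesssim\vartheta/T'$, \eqref{eq:Glip} shows that $u_i$ varies by at most $w'\Lambda^{-1/2+o(1)}$ over distances $\lesssim1$. A sample deviates from this walk at $\lesssim m$ pieces or visits to $U$. Each moves it a distance $\lesssim1$, contains an extra ring with probability $\lesssim1/\Lambda$, and adds $\lesssim n\vartheta w'/\Lambda$ to $Y$. As $m=\Lambda^{o(1)}$, each sample has conditional mean $u_{j-2}(x')+O(w'\Lambda^{-1/3})$, where $x'$ is a passage next to its first jump.

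In the new units, $x'$ and the support of $\mu$ lie within $O(b^6)$ of $x$ and $y$. By Proposition~\ref{prop:llt}(iii) and the local central limit theorem for $g$,
\[
u_{j-2}(x')=w'\big(k_{\ell'}(x-y)+O(b^6\ell^{-3/2})\big).
\]
The error here is $O(b^{-44}w'/\ell)$. Azuma's inequality and \eqref{eq:Y} now give the pointwise estimate in (G4).

Finally, a single sample repeats an edge with probability $\lesssim\theta$. Otherwise its diameter is w.o.p.\ $O(b^3\sqrt{\ell\Lambda})$ in the old units, as in the proof of (G1). This gives the tail estimate.
\end{proof}

Any ratio of scales between $n$ and $n^{10A}$ is a product of $O(\sqrt b)$ allowed values of $\Lambda$. Over these rounds $n$ changes by a factor $1+o(1)$, and $\beta$ remains at most $n^{o(1)}(\beta_0+1/n)$, where $\beta_0$ is its initial value. So the proposition can be iterated if $\beta_0\le n^{\eps-1}$.

\subsection{Removal of defects}

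\begin{definition}
We say that $\mathsf H(T)$ holds if there is a scale $(T,L,\rho)$ with $n/\nu(T)\in[\frac12,2]$ such that, with $R=R(T)$:
\begin{enumerate}
\item[(H1)] the canonical network is good at each given point with probability at least $1-n^{-K}$;
\item[(H2)] for $j=2,4$, we have $\alpha_j(R)\ge n^{-K_0}$ and $\alpha_j(n^{1/10}L)\ge(1-n^{\eps-1})\alpha_j(R)$.
\end{enumerate}
\end{definition}

In this case $\rho=(2+o(1))\alpha_4(R)$ by (G4). By (G1), a bad hub of a good network is not in $V_{n^{1/10}L}$, so $\beta\le n^{\eps-1}$.

\begin{proposition}\label{prop:heal}
Suppose that $\mathsf H(T)$ holds, with $T\ge p^{-3A}$, and let $T^+\asymp n^{K_0+5}T$. Then (H1) holds at $T^+$, for a scale with $n^+=(1+o(1))n$.
\end{proposition}
\begin{proof}
Use a torus of side about $n^{K_0+10}$, on which the canonical network is admissible. Sample all the rounds of switching that lead from $T$ to $T^+$, and let $\omega^+$ be the result. By Lemma~\ref{lem:switch}, its law is within $n^{-2K}$ of $\mu_p$. Put $V'=V_{R(T^+)}(\omega^+)$. A site outside $V'$ has a ray returning within $CR(T^+)^2\le T^+/4$ lattice steps. With Lemma~\ref{lem:switch}, this shows that $V'$ satisfies \eqref{eq:Vprime} in the last round. So if the initial network is good, then $(\omega^+,V')$ is good outside a negligible event.

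For each $z$ in a net of $O(\Vol)$ points, let $\omega^z$ be $\omega$ with the states that determine goodness at $z$ resampled. Goodness of $\omega$ at $z$ is independent of $\omega^z$. Hence, except with probability $O(\Vol^2n^{-2K})$, either $\omega$ or some $\omega^z$ has a good canonical network.

Fix such a $z$, and centre the balls $U_j$ there. At the hubs in $U_0$, perform all rounds of switching at the outset. This leaves a defective network, whose model is the canonical network of $\omega^z$. At the other hubs in $U$, perform all rounds during the first round. By case (B) of Proposition~\ref{prop:step}, the result is good once the hubs in $U$ are removed. It agrees outside $U$ with the switched model, so case (A) applies in all later rounds. The final configuration is still $\omega^+$. The ball $U$ has $\lesssim L^2\le Cn^{K_0+1}T$ sites, so \eqref{eq:Vprime} still holds in the last round.

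The total failure probability is $O(\Vol^2n^{-2K})$, which is less than $(n^+)^{-K}$.
\end{proof}

\section{Closure and stiffness}\label{sec:loop}

Mark each passage at a site of $V_R$ independently with probability $h$. Let $M(h,R)$ be the probability that $\cyc$ carries a mark. A \emph{strand} is a path between consecutive marks. Let $\sigma(h,R)$ be half the expected sum, per lattice site, of the squared displacements of strands, in lattice units. To make this a local quantity, we count only strands of diameter at most $\nu(1/h)(h\alpha_4(R))^{-1/2}$.

Throughout this section $T\ge p^{-3A-1}$, and we assume $\mathsf H(T)$, as well as $\mathsf H(T_-)$ for some $T_-\asymp n^{-1/10}T$. Put
\[
R=R(T),\qquad n_*=\bar mDn,\qquad h=1/(\lambda T),\qquad z=1-h.
\]
We take the canonical network on a torus of side about $n^{10}$, switch it with probability $q=1/T$, and follow rays for length $b^2/h$. By Lemma~\ref{lem:switch}, we may compute $M$, $\sigma$ and $\alpha_j$ in $(\omega',V)$ on the event $\cG$, with error at most $n^{-K/2}$. By Lemmas~\ref{lem:green} and~\ref{lem:expl}, rays have w.o.p.\ diameter $\lesssim\sqrt\lambda$. So the cutoff in $\sigma$ and the winding of trajectories around the torus can be ignored.

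\subsection{Returns}
For distinct legs $o,i$ of a hub $v$, let $\pi_t(o,i)$ be the probability, given $\omega$, that the ray of $\omega'$ from $o$ returns at length $t$ through $i$. It does not depend on the state at $v$.

\begin{lemma}\label{lem:return}
Let $n^{1/10}\le\lambda\le n^{1-10\eps}$. On $\cG$, outside a negligible event, the following hold.
\begin{enumerate}
\item[(i)] Except with probability $\lesssim\lambda\theta$, a ray has only ordinary pieces, and no return, after length $b^3T$.
\item[(ii)] If $v$ is not bad, a ray from $v$ returns with probability $\lesssim\theta$. It both returns and has two collisions with probability $\lesssim\lambda\theta^2$. Moreover,
\begin{equation}\label{eq:return}
\sum_t htz^{t-1}\pi_t(o,i)=\frac{1+O(n^{-2\eps})}{4\pi n_*}.
\end{equation}
\end{enumerate}
The same holds for returns to a lattice edge, which we call bad if its trajectory has length at most $b^4T$.
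\end{lemma}
\begin{proof}
With no collision, all pieces after the first $O(1)$ are ordinary, and ordinary pieces avoid $v$. So (i) follows from Lemma~\ref{lem:expl}.

Call a ring a \emph{hit} if its partner lies in the zone of a passage at $v$. Hits are collisions. The probability that a step ends in a hit is $\lesssim\theta$, and as a function of the starting point it has $L^1$ norm $\lesssim1/n$. By Lemmas~\ref{lem:green}(iii) and~\ref{lem:expl}, the expected number of future hits is at all times $\lesssim\theta$. Without a hit, the ray can only advance through these zones along $\omega$, from its initial leg or from their far ends. It advances by $O(b^3T)$ in all, and so cannot return. This gives the first two claims of (ii).

Compare the ray with the walk started along $o$. For either process, consider an arrival through $i\ne o$ after length $b^3T$. It either requires two collisions, or occurs on the piece that follows the first collision. In the latter case the two processes agree up to the arrival. Earlier arrivals contribute $\lesssim\theta/\lambda$ to the sum in \eqref{eq:return}. So we may replace the ray by the walk, with error $\lesssim\lambda\theta^2+\theta/\lambda$.

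During step $j$ we have $t-jT\lesssim\sqrt j\,T$ w.o.p. So we may replace $htz^{t-1}$ by $(j/\lambda)(1-1/\lambda)^j$, with error $\lesssim\theta\lambda^{-1/2}$. The probabilities that a step from $y$ arrives through $i$ sum over $y$ to $T/2$. By Proposition~\ref{prop:llt}(iii), the sum in \eqref{eq:return} is therefore
\[
\frac T2\cdot\frac{\lambda w}{\bar m}\,g^{*2}(0)\,(1+O(n^{-2\eps})).
\]
Since $g^{*2}(0)=1/(2\pi\lambda D)$, this proves \eqref{eq:return}.
\end{proof}

\begin{corollary}\label{cor:arms}
There is an absolute constant $C_1$, not depending on $K_0$, such that
\begin{equation}\label{eq:arms}
\alpha_j(n^{3/10}L)\ge(1-C_1b/n)\,\alpha_j(n^{1/10}L),\qquad j=2,4.
\end{equation}
For $n^{1-20\eps}\le\lambda\le n^{1-10\eps}$,
\begin{equation}\label{eq:M}
M(h,R)=(1+O(n^{-1/2}))\,\alpha_2(R),\qquad
h\,\partial_h\log M(h,R)=\frac{1+O(n^{-\eps})}{4\pi n_*}.
\end{equation}
\end{corollary}
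\begin{proof}
By Lemmas~\ref{lem:green}(i) and~\ref{lem:expl}, a ray whose diameter lies between $n^{1/10}$ and $2n^{3/10}$ has w.o.p.\ length between $n^{1/10}T$ and $n^{7/10}T$. Sum \eqref{eq:return} over the $O(b)$ dyadic values of $\lambda$ in this range. This bounds the loss in \eqref{eq:arms} from hubs and edges that are not bad. By (H2), bad hubs have density at most $\theta\alpha_4(R)$, and bad edges whose trajectory contains a hub have density at most $\theta\alpha_2(R)$. By Lemma~\ref{lem:return}(i), they contribute $o(1/n)$ to the relative loss.

Let $\kappa$ be the length of $\cyc$ in $\omega'$. Then $M=\E[1-z^\kappa]$ and $h\partial_hM=\E[h\kappa z^{\kappa-1}]$. Apply Lemma~\ref{lem:return}(ii) to edges that are not bad. Bad edges contribute $\lesssim\theta(\lambda\theta+1/\lambda)\alpha_2(R)$ to the derivative. This gives \eqref{eq:M}.
\end{proof}

\subsection{A harmonic coordinate on legs}
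For a leg $o$ of a hub, let $o^\dagger$ be the leg through which its ray enters the next hub. Switching does not affect this map. If $o$ belongs to a passage in $\X$, let $a(o)$ be the mean of $H$ after one step of the walk started along $o$. On any other trajectory let $a$ be constant, equal to the average of $H$ on a unit square that the trajectory meets.

Let $\Pi$ be the pairing of legs in $\omega'$, and $W=\E[\Pi\mid\omega]$. The increment of $a$ for a ray entering a hub through $i$ is
\[
\xi(i)=a(\Pi i)-a(i^\dagger).
\]
At a hub with both passages in $\X$, harmonicity of $H$ gives $a(i^\dagger)=(Wa)(i)$, so that $\xi(i)$ has mean zero. By \eqref{eq:chi}, $\xi\lesssim1$ at switched hubs, and $\xi\lesssim q$ at the others.

Let $\zeta(o)$ be $a(o)$ minus the position of $o^\dagger$. Write $\zeta=\zeta_0+\zeta_1$, where $\zeta_0(o)$ is the mean displacement from $o^\dagger$ to the first ring, and $\zeta_0=0$ off $\X$. Let $\bE$ denote expectation on $\cG$, summed over all legs $o$ and divided by $4\Vol$. Its total mass is $\frac12\bar mnT(1+O(\theta))$. Let $\Delta_1$ be the displacement from $o$ to $o^\dagger$, and put $\delta=n^{-1/1000}$.

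\begin{lemma}\label{lem:decor}
Each of $\bE|\zeta_1(o)|^2$, $\bE[\zeta_0(o)\cdot\zeta_0(o^\dagger)]$ and $\bE|\Delta_1|^2$ is $\lesssim\delta^2nT$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:switch}, we may produce $\omega$ by switching the canonical network at $T_-$, with $T'=T$ in \eqref{eq:q}. By (H2), the two hub sets differ by a fraction at most $\theta$. So, for a uniformly chosen leg and with probability $1-O(b^C\theta)$, the first two rings of the walk at scale $T$ are the first two extra rings of the exploration at scale $T_-$. The bound on $\Delta_1$ follows from (G1) at $T_-$.

Two rays run until an extra ring have a collision with probability at most $n^{-1/2}$. Otherwise they follow independent walks. By Proposition~\ref{prop:llt}(ii), each has mean displacement $\lesssim n^{-1/400}$, in units of $L$. Applied to the two directions from $o$, this gives the second bound.

Next let $d_2(o)$ be the mean displacement in the second step of the walk started along $o$. Apply the same argument to two rays that jump off the trajectory of $o$ at independent geometric times. This gives $\bE|d_2|^2\lesssim\delta^2nT$. Now $Pd(x)$ is the average of $d_2$ over the two legs of $x$. So $u=(I-P)^{-1}Pd$ has $\av{|u|^2}\lesssim\delta^2$, by Lemma~\ref{lem:var}. Since $\chi=d+u$, on $\X$ the function $\zeta_1(o)$ is $d_2(o)$ plus the mean of $u$ after one step. The other legs form a fraction $O(\theta)$. On them $\zeta_1$ is bounded by $b^C$ plus a local average of $|u|$, and (G4) completes the proof.
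\end{proof}

\subsection{Growth of the stiffness}

\begin{proposition}\label{prop:sigma}
Let $n^{1-19\eps}\le\lambda\le n^{1-10\eps}$ and $h\le h'\le3h$. Then
\[
\sigma(h,R)=(1+O(n^{-\eps}))\,n_*,\qquad
\sigma(h,R)-\sigma(h',R)=\frac1{4\pi}\log\frac{h'}h+O(n^{-\eps}).
\]
\end{proposition}
\begin{proof}
A strand follows the walk except with probability $\lesssim\lambda\theta$. So the first claim follows from \eqref{eq:moments}.

For the second, let $o=o_1,o_2,\dots$ be the successive outgoing legs of a ray of $\omega'$. Let $\kappa$ be the length of its trajectory, and $\Delta_t$ the displacement from $o_1$ to $o_t^\dagger$. Then
\[
\sigma=h^2\sum_{t\ge1}z^{t-1}\Phi(t),\qquad \Phi(t)=\bE[|\Delta_t|^2;\,t\le\kappa].
\]
The measure $\bE$ is invariant under shifting and reversing the ray. Define $\tilde\Phi$ and $\tilde\sigma$ in the same way, with $\Delta_t$ replaced by
\[
Y_t=a(o_t)-a(o_1^\dagger)=\Delta_t+\zeta(o_t)-\zeta',\qquad \zeta'=\zeta(o_1^\dagger).
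\]
Extending the path at its front adds $\xi^+=\xi(o_t^\dagger)$ to $Y_t$. Extending it at its back subtracts $\xi^-=\xi(o_1)$.

\medskip\noindent\textbf{Change of coordinate.}
By reversal,
\[
\Phi(t)-\tilde\Phi(t)=\bE[4Y_t\cdot\zeta'+2|\zeta'|^2-2\zeta(o_t)\cdot\zeta';\ t\le\kappa].
\]
Write $Y_t$ as $Y_1$ plus its increments. These sum to zero around a closed trajectory, so we may stop the sum at $\kappa$ in place of imposing $t\le\kappa$. Put $\Sigma=\sum_{t\le\kappa}z^{t-1}\zeta(o_t)$. Summing over $t$, and using reversal and the case $t=1$, we find
\begin{align*}
\sigma-\tilde\sigma+h\tilde\Phi(1)
={}&h\,\bE\big[|\Delta_1|^2+2\zeta(o_1)\cdot\zeta'\big]
-h\,\bE\big[(4Y_1\cdot\zeta'+2|\zeta'|^2)z^\kappa\big]\\
&-2h^2\,\bE[\zeta'\cdot\Sigma]+4hz\,\bE[\xi^-\cdot\Sigma].
\end{align*}
We show that the right side is $O(n^{-\eps})$. Note that $hnT\le n^{20\eps}$, and that $Y_1,\zeta_0\lesssim1$. Lemma~\ref{lem:return} gives $\bE z^\kappa\lesssim\theta nT$. With Lemma~\ref{lem:decor}, the first two terms are $\lesssim n^{20\eps}\delta$.

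Let $\mathcal A$ be the average of $|\zeta_1|$ on a ball about $o$ of radius $b^C\sqrt\lambda$, large enough to contain the ray. We claim that w.o.p.
\begin{equation}\label{eq:Sigma}
h\Sigma\lesssim\delta+\mathcal A .
\end{equation}
On this ball $\zeta\lesssim\mathcal A+\sqrt\lambda$, by \eqref{eq:chi}. This handles the pieces that are not ordinary, and with Lemma~\ref{lem:green}(iii) it handles $\zeta_1$. The sum of $\zeta_0/T$ over a step from $x$ has a mean $f(x)$, which is a field of range $\lesssim1$. By lattice symmetry $\av f=0$. Proposition~\ref{prop:llt}(i), with parameter $n^{1/4}$, and the resolvent equation give
\[
f=(I-P)u+O(b^Cn^{-1/48}),\qquad u\lesssim n^{1/4}.
\]
By Azuma's inequality, the partial sums of $\zeta_0$ along a stretch are $\lesssim\delta\lambda T$. Summation by parts gives \eqref{eq:Sigma}.

The third term is therefore $\lesssim n^{20\eps}\delta$. In the fourth, suppose first that the initial hub is not bad. If the ray does not return, then $\Sigma$ is independent of $\xi^-$, which has mean zero. Since $\E|\xi^-|\lesssim q$ and a return has probability $\lesssim\theta$, these hubs contribute $\lesssim n\theta\delta$. By Bernstein's inequality, bad hubs form w.o.p.\ a fraction $\lesssim1/\lambda$ of each ball of radius $\sqrt\lambda$. So they contribute $\lesssim n\delta/\lambda$.

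\medskip\noindent\textbf{Second differences.}
Extend a path of length $t$ at neither end, at one end, or at both. If $\kappa=t+1$, the two added edges coincide, and the doubly extended $Y$ is the value of $Y_1$ for that edge. With $F(t)=\bE[|Y_1|^2;\kappa=t]$, we obtain
\[
\tilde\Phi(t+2)-2\tilde\Phi(t+1)+\tilde\Phi(t)=\Psi(t)+F(t)-F(t+1),
\]
where
\[
\Psi(t)=\bE\big[-2\,\xi^+\!\cdot\xi^-\,\one_{\kappa>t}+(|Y_t|^2-|Y_1|^2)\one_{\kappa=t}\big].
\]
Sum by parts, and use $h\bE[|Y_1|^2z^\kappa]\lesssim n^{20\eps}\theta$. With the previous step, this gives
\begin{equation}\label{eq:sigmaPsi}
\sigma(h,R)=\tilde\Phi(2)-\tilde\Phi(1)+F(1)+\sum_{t\ge1}z^t\Psi(t)+O(n^{-\eps}).
\end{equation}
The first three terms do not depend on $h$. It remains to show that
\begin{equation}\label{eq:goal}
\sum_thtz^{t-1}\Psi(t)=\frac1{4\pi}+O(n^{-\eps}),
\end{equation}
and to integrate this with respect to $\log h$.

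\medskip\noindent\textbf{The main term.}
Let $v$ and $v'$ be the hubs at the two ends of the path. The main term comes from $v'=v$, when $v$ is not bad and the ray is making its first return, through a leg $i\ne o$. The integrand in $\Psi$ then depends only on $o$, $i$ and the state at $v$, and its mean is $\lesssim q$. By \eqref{eq:return}, every pair $(o,i)$ receives the weight $(1+O(n^{-2\eps}))/(4\pi n_*)$.

Regard $a$ and $\xi=(\Pi-W)a$ as functions on the four legs of $v$. Since $\sum_i\xi(i)=0$, the integrands sum over $(o,i)$ to
\[
2\langle\xi,(I+\Pi)\xi\rangle+\|(\Pi-I)Wa\|^2-\|(I-W)a\|^2 ,
\]
with Euclidean norms. The three pairings commute. On a common eigenvector, $\Pi$ acts as a random sign $s$, with mean $\mu$ say. The expectation of the last display is then a multiple of
\[
\E\big[2(s-\mu)^2(1+s)+(s-1)^2\mu^2-(1-\mu)^2\big]=1-\mu^2=\E(s-\mu)^2 .
\]
So the integrands have total mean $\E\|\xi\|^2$. Along the walk, the martingale $a$ has variance $2D$ per step, and thus $2D/T$ per passage. Hence $\bE|\xi|^2=n_*(1+O(b^C\theta))$, and the main term is $1/(4\pi)+O(n^{-\eps})$.

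\medskip\noindent\textbf{The other terms.}
Call an end hub \emph{special} if it also occurs in the interior of the path, or has a passage outside $\X$. If $v\ne v'$, condition on the states at the interior hubs. Then $\xi^+\cdot\xi^-$ has mean zero unless both ends are special. So every remaining term has $v$ bad or revisited, and has $v'$ special or equal to $v$.

Condition on the state at $v$; averaging over it gives a factor $\lesssim q$. By Lemma~\ref{lem:expl}, (G2) and (G3), the ray makes $\lesssim\lambda\theta T$ passages in $\X$ at special hubs. So the unswitched special hubs contribute $\lesssim\lambda\theta$ to $\sum_t|\xi^+|$. There are $\lesssim1$ visits to switched special hubs or to $v$. Those before length $b^3T$ have weight $ht\lesssim1/\lambda\le\lambda\theta$.

Bad hubs $v$ form a fraction at most $\theta$, and for them a later visit has probability $\lesssim\lambda\theta$. Any other hub $v$ is revisited with probability $\lesssim\theta$. A return to it, followed by a later visit of this kind, requires two collisions: after a single hit that leads to $v$, the ray meets no other known switch. By Lemma~\ref{lem:return}, the remaining terms therefore total
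\[
\lesssim nT\cdot q\cdot\lambda\theta^2\le n^{-6\eps}.
\]
This proves \eqref{eq:goal}, and with \eqref{eq:sigmaPsi} the proposition.
\end{proof}

\begin{lemma}\label{lem:clock}
Let $n^{1-19\eps}\le\lambda\le n^{1-11\eps}$ and $R\le R'\le2R$. Then
\[
\sigma(h,R')=\sigma(h,R)+O(n^{-\eps}),\qquad M(h,R')=(1+O(n^{-1-\eps}))M(h,R).
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:switch}, we may use the hub set $V'=V_{R'}(\omega)$ in $\omega'$. Lower the marking probability on $V\setminus V'$ continuously to zero. Let $\Delta$ and $\Delta'$ be the displacements from a passage $x$ to the next marks in the two directions. A mark at $x$ changes half the sum of squared displacements by $\Delta\cdot\Delta'$.

Suppose that the trajectory of $x$ in $\omega$ is longer than $b^4T$. Then the two rays follow independent walks, except with probability $\lesssim\lambda\theta$. The step at which each is first marked can be coupled with an independent geometric variable of mean $\lambda$, to within $\lesssim\sqrt\lambda$ steps. By Proposition~\ref{prop:llt}(ii),
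\[
\E[\Delta\cdot\Delta']\lesssim\lambda(\lambda\theta+\lambda^{-1/20}).
\]
A fraction at most $\theta$ of the hubs lie outside $V'$. So these passages change $\sigma$ by $\lesssim n\theta(\lambda\theta+\lambda^{-1/20})$.

A trajectory of length $\tau\le b^4T$ is switched or marked with probability $O(\tau/T)$. By (G3), it has $\lesssim\theta T$ passages outside $V'$. Such trajectories contain a fraction $O(\theta)$ of all passages, so they change $\sigma$ by $\lesssim n\theta^2$.

For $M$, work in $\omega$. By (G3), a trajectory of length at least $T$ loses a fraction $O(\theta)$ of its passages. By \eqref{eq:M}, this changes $M$ by $O(\theta M/n)$. By (H2), shorter trajectories contribute $O(\theta M/\lambda)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:end}

Put $T_k=2^k$, $\nu_k=\nu(T_k)$ and $R_k=R(T_k)$. With $h_k=1/(T_k\nu_k^{1-15\eps})$, let $\sigma_k=\sigma(h_k,R_k)$ and $M_k=M(h_k,R_k)$. We prove $\mathsf H(T_k)$ for all $T_k\ge p^{-3A}$.

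\medskip\noindent\textbf{The first scales.}
Let $p^{-3A}\le T\le p^{-5A}$. Start from the network of Lemma~\ref{lem:empty} at a scale $T_*$, and iterate Proposition~\ref{prop:step} up to $T$, with every site a hub. By \eqref{eq:compose}, \eqref{eq:q} and continuity, we can choose $T_*=(1+o(1))/p$ so that the final configuration has law exactly $\mu_p$. Taking $V'=V_{R(T)}$ in the last round gives (H1), with $n=(2+o(1))/p$.

We also have $\beta\le n^{-1+o(1)}$. A site outside $V_r$ is a bad hub when $Cr^2\le T$. So, taking $T=p^{-5A}$,
\begin{equation}\label{eq:init}
\alpha_2(r)\ge\alpha_4(r)\ge1-p^{1-o(1)},\qquad r\le p^{-2A-10}.
\end{equation}
Thus $\mathsf H(T)$ holds for $p^{-3A}\le T\le p^{-4A}$. Let $k_1$ be the first index with $T_{k_1}\ge p^{-3A-1}$. By Proposition~\ref{prop:sigma} and \eqref{eq:M}, $\sigma_{k_1}=(2+o(1))/p$ and $M_{k_1}=1-o(1)$.

\medskip\noindent\textbf{The induction.}
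Let $T_k>p^{-4A}$, and assume $\mathsf H$ at the earlier scales. For $k_1\le j<k$, Corollary~\ref{cor:arms}, Proposition~\ref{prop:sigma} and Lemma~\ref{lem:clock} give
\begin{equation}\label{eq:rec}
\sigma_{j+1}=\sigma_j+\frac{\log2}{4\pi}+O(\nu_j^{-\eps}),\qquad
\log\frac{M_j}{M_{j+1}}=\frac{\log2+O(\nu_j^{-\eps})}{4\pi\sigma_j}.
\end{equation}
Since $\nu_{j+1}-\nu_j=\log2/(4\pi)$, we get $\sigma_j=(1+o(1))\nu_j$ as $p\to0$, uniformly in $j$. By Proposition~\ref{prop:sigma}, the parameter $n$ at $T_j$ is also $(1+o(1))\nu_j$. So the errors in $n$ from Proposition~\ref{prop:heal} do not accumulate. Applying that proposition from a suitable $T_j$ gives (H1) at $T_k$, with $n/\nu_k\in[\frac12,2]$.

For (H2), apply \eqref{eq:arms} along a subsequence of scales with successive ratios about $\nu^{1/10}$. Since $L^2\asymp\nu T/\alpha_4(R)$, the corresponding intervals of distances overlap, and they extend beyond $n^{1/10}L$ at $T_k$. On each interval $\log\alpha_j$ falls by $O(\nu^{-1}\log\nu)$, while $\nu$ rises by at least $c\log\nu$. With \eqref{eq:init}, this gives $\alpha_j(R_k)\ge\nu_k^{-C_2}$, for a constant $C_2$ depending only on $C_1$. We fix $K_0=\max(10,C_2+1)$.

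The ratio $L/R_k$ is then at most $n^{A+K_0}$. So boundedly many of these intervals, together with the range of \eqref{eq:init}, cover $[R_k,n^{1/10}L]$. The range of \eqref{eq:init} is needed only while $n\asymp1/p$. The relative loss on $[R_k,n^{1/10}L]$ is therefore $n^{-1+o(1)}$. This proves (H2) and completes the induction.

\medskip\noindent\textbf{Concluding.}
Now \eqref{eq:rec} holds for all $j\ge k_1$. It gives $\sigma_k/\nu_k\to1$, and
\[
\sigma_{k+1}M_{k+1}=\sigma_kM_k\,(1+O(\nu_k^{-1-\eps})).
\]
The errors have sum $O(p^\eps)$. Hence $\sigma_kM_k$ converges to a limit in $(0,\infty)$, which we call $c(p)/(4\pi)$. Also $\sigma_kM_k=(2+o(1))/p$ as $p\to0$, uniformly in $k$.

By \eqref{eq:M}, $\alpha_2(R_k)=(1+O(\nu_k^{-1/2}))M_k$. For $R_k\le r\le R_{k+1}$ we have
\[
\nu_k=\frac2p+\frac{\log r}{2\pi}+O(\log\nu_k).
\]
With \eqref{eq:init} for $r\le R_{k_1}$, this proves both claims about $\diam\cyc$.

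A trajectory with $t$ edges has diameter at least $c\sqrt t$, so $\P[|\cyc|\ge t]\le\alpha_2(c\sqrt t)$. Conversely, (G1) and (H2) give
\[
\P[|\cyc|\ge T_k]\ge\alpha_2(n^{1/10}L)-n^{-K}\ge(1-O(\nu_k^{-1/2}))\,\alpha_2(R_k).
\]
This proves both claims about $|\cyc|$. In particular $\cyc$ is almost surely finite. There are countably many edges, so almost surely every trajectory is finite.\qed

\end{document}
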